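\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cc}[1]{\mathcal{#1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{A polynomial bound for packing directed cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reed, Robertson, Seymour and Thomas showed that a digraph without $k$ vertex-disjoint directed cycles can be made acyclic by deleting a number of vertices which depends only on $k$. The bounds known for this number have been towers of exponentials. In this paper we show that $O(k^{50})$ vertices suffice. To do so we turn a large fractional packing of cycles into a long linked directed path-decomposition of an acyclic subdigraph, together with many paths leading from its end back to its start. We then grow arborescences along this decomposition, and use them to split the resulting closed linkage into many cycles.
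\end{abstract}

\section{Introduction}
Given a digraph $D$, let us write $\nu(D)$ for the largest number of pairwise vertex-disjoint directed cycles in $D$. A \emph{feedback vertex set} is a set of vertices which meets every directed cycle, and we write $\tau(D)$ for the size of a smallest such set. Clearly $\nu(D)\leq\tau(D)$. For undirected graphs, Erd\H{o}s and P\'osa \cite{EP65} showed that the corresponding parameters are never far apart.

\begin{theorem}[Erd\H{o}s and P\'osa]
Every graph contains either $k$ vertex-disjoint cycles, or a set of $O(k\log k)$ vertices which meets every cycle.
\end{theorem}

Younger \cite{Y73} conjectured that $\tau$ is bounded by a function of $\nu$ in digraphs too. The case $\nu=1$ was settled by McCuaig \cite{M93}, the planar case by Reed and Shepherd \cite{RS96}, and the full conjecture by Reed, Robertson, Seymour and Thomas \cite{RRST96}.

\begin{theorem}[Reed, Robertson, Seymour and Thomas]\label{t:RRST}
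There is a function $f$ such that every digraph $D$ with $\nu(D)<k$ satisfies $\tau(D)\leq f(k)$.
\end{theorem}

The function given by their proof is not elementary, whereas the lower bound they report, due to Alon, is only of order $k\log k$. Recently Hatzel, Kreutzer, Milani and Muzi \cite{HKMM24,HKMM26} obtained an elementary bound, a tower of exponentials of fixed height. As far as we know this is the best previous bound for general digraphs.

Much more is known if the cycles are allowed to overlap. A \emph{fractional packing} in $D$ assigns a weight $y(C)\geq 0$ to each directed cycle $C$, in such a way that the cycles through any one vertex have total weight at most $1$. We write $\tau^*(D)$ for the largest total weight of a fractional packing, so that $\nu(D)\leq\tau^*(D)\leq\tau(D)$. We will use the following result of Seymour \cite{S95}. Here and below logarithms are to base $2$.

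\begin{theorem}[Seymour]\label{t:frac}
There is a constant $c$ such that every digraph $D$ which contains a directed cycle satisfies
\[
\tau(D)\leq c\,\tau^*(D)\log\big(4\tau^*(D)\big)\log\log\big(4\tau^*(D)\big).
\]
\end{theorem}

Masa\v{r}\'ik, Muzi, Pilipczuk, Rz\k{a}\.zewski and Sorge \cite{MMPRS22} showed that if $D$ has no $k$ directed cycles using each vertex at most twice, then $\tau(D)=O(k^6)$. It has remained open whether a polynomial bound holds for cycles which are really disjoint.

One difficulty is that Menger's theorem provides disjoint paths without saying which end is joined to which. So, even if we can close up many disjoint paths, they may form a single long cycle. Part of our approach to this resembles the work of Erde \cite{E20} on directed path-decompositions. Building on \cite{BRST91,D95}, he finds arborescences as butterfly minors by moving along a sequence of nested directed separations which are linked by disjoint paths. The part of the arborescence built so far is carried forward on these paths, and a new branch is added at each step. We will also grow arborescences along a linked decomposition. Either they acquire many leaves, in which case they let us choose how the ends of the paths are matched, or their growth stalls, in which case we can move the paths while preserving their order. Both outcomes lead to many disjoint cycles, and we obtain the following.

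\begin{theorem}\label{t:main}
There is a constant $C$ such that, for every $k\geq 1$, every digraph contains either $k$ vertex-disjoint directed cycles, or a set of at most $Ck^{50}$ vertices which meets every directed cycle.
\end{theorem}

By applying Theorem \ref{t:main} to the line digraph, we see that every digraph also contains either $k$ edge-disjoint directed cycles, or a set of at most $Ck^{50}$ edges which meets every directed cycle.

The proof draws on several earlier ideas. Working in the acyclic digraph left by a minimum feedback vertex set, and looking for linkages which preserve or reverse an order, both go back to \cite{RRST96}. Dense families of crossing paths are exploited in \cite{MMPRS22}. The decompositions we use are close relatives of the path-of-sets systems of Chekuri and Chuzhoy \cite{CC16} and of the paths of well-linked sets of \cite{HKMM24}. We mention further sources where they are used.

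The paper is structured as follows. In Section \ref{s:mix} we introduce the decompositions we work with, which we call mixers. In Section \ref{s:arb} we grow arborescences in a mixer, and show that a mixer whose end is joined back to its start gives many disjoint cycles. In Section \ref{s:close} we give a condition under which these return paths can be found. Finally, in Section \ref{s:frac} we use a fractional packing to construct a mixer satisfying this condition, and prove Theorem \ref{t:main}.

\section{Mixers}\label{s:mix}
All our digraphs are finite. From now on paths, walks and cycles are directed, and disjoint means vertex-disjoint. An \emph{$A$--$B$ path} meets $A$ precisely in its first vertex and $B$ precisely in its last.

It will be convenient to think of a digraph as being wound around a circle. We say that $D$ is \emph{layered} if, for some $M\geq2$, its vertex set is the disjoint union of sets $V_0,\ldots,V_{M-1}$ such that every edge goes from some $V_t$ to $V_{t+1}$, with indices taken modulo $M$. The vertices of $V_t$ are said to be on \emph{level} $t$. The edges from $V_{M-1}$ to $V_0$ are \emph{winding}, and a path is \emph{forward} if it has no winding edge. Note that the level increases by one along each edge of a forward path, and so a concatenation of forward paths is again a forward path.

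\begin{lemma}\label{l:layer}
Every digraph $D$ has a layered subdivision $D'$ such that $\nu(D')=\nu(D)$ and $|V_0|=\tau(D')=\tau(D)$.
\end{lemma}
\begin{proof}
Let $T$ be a minimum feedback vertex set, and let $v_1,\ldots,v_{M-2}$ be an ordering of $V(D)\setminus T$ in which every edge of $D-T$ goes from an earlier to a later vertex. We place $T$ on level $0$ and $v_t$ on level $t$. If $(u,v)$ is an edge with $v\notin T$, then $u$ is on a lower level than $v$, and we subdivide the edge with one vertex on each level in between. If $v\in T$, we subdivide it with one vertex on each level above that of $u$, up to and including $M-1$. The resulting digraph is layered, with $V_0=T$.

Subdividing edges does not change $\nu$. Nor does it change $\tau$, since in a feedback vertex set we can replace a subdividing vertex by the tail of its edge.
\end{proof}

Given a layered digraph $D$, a \emph{mixer of length $n$} is a subdigraph $U$ without winding edges, together with levels $\theta_0<\theta_1<\cdots<\theta_n$, such that:
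\begin{itemize}
\item every vertex of $U$ is on one of the levels $\theta_0,\theta_0+1,\ldots,\theta_n$;
\item the set $X_i$ of vertices of $U$ on level $\theta_i$ is non-empty for each $i$;
\item for all $1\leq i\leq n$, $x\in X_{i-1}$ and $y\in X_i$, there is a path in $U$ from $x$ to $y$.
\end{itemize}
The \emph{$i$th bag} $U_i$ is the subdigraph of $U$ induced on the levels from $\theta_{i-1}$ to $\theta_i$, and its \emph{interior} is $V(U_i)\setminus(X_{i-1}\cup X_i)$. Distinct bags have disjoint interiors. A \emph{track} is an $X_0$--$X_n$ path in $U$; it meets each $X_i$ exactly once. A \emph{return} is an $X_n$--$X_0$ path in $D$ with no inner vertex in $U$.

\subsection{Linked mixers}
We say that a mixer is \emph{linked}, of \emph{width} $w$, if $|X_i|=w$ for every $i$ and there are $w$ disjoint tracks. In this case we fix $w$ such tracks and call them the \emph{lanes}. The bags, listed in reverse order, then form a linked directed path-decomposition of $U$ in the sense of \cite{E20}, whose adhesion sets all have size $w$.

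The definition only allows us to change lanes with one path at a time. However, over a longer stretch we can move many paths at once.

\begin{lemma}\label{l:link}
Let $U$ be a linked mixer, and let $A\subseteq X_a$ and $B\subseteq X_b$ with $|A|=|B|=p\leq b-a$. Then there are $p$ disjoint $A$--$B$ paths in $U$.
\end{lemma}
\begin{proof}
Let $Z$ be a set of fewer than $p$ vertices. Then $Z$ misses some lane $P$ through $A$, some lane $P'$ through $B$, and the interior of some bag $U_i$ with $a<i\leq b$. We can follow $P$ from $A$ to $X_{i-1}$, cross $U_i$ to the vertex of $P'$ in $X_i$, and follow $P'$ to $B$, all without meeting $Z$. The result follows by Menger's theorem.
\end{proof}

\section{Finding an arborescence in a mixer}\label{s:arb}
Let $U$ be a linked mixer. A \emph{jump} from a lane $x$ to a different lane $y$ is a path in $U$ from $x$ to $y$ with no inner vertex on any lane. For each $i$ let $\Gamma_i$ be the digraph on the set of lanes in which $(x,y)$ is an edge if $U_i$ contains a jump from $x$ to $y$. A path across $U_i$ changes lanes only by jumps, and so each $\Gamma_i$ is strongly connected. The use of such sequences of digraphs is taken from \cite{HKMM24}.

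We cannot afford to look for many equal terms in this sequence. Instead we grow an arborescence through it, from the last term towards the first. An \emph{in-arborescence} is a rooted tree with all edges directed towards the root, and its \emph{leaves} are its vertices of in-degree $0$. A \emph{schedule} for an in-arborescence $F$ assigns to each edge $e$ an index $\lambda(e)$ with $e\in E(\Gamma_{\lambda(e)})$, such that $\lambda$ is strictly increasing along every path in $F$. The two outcomes of the next lemma resemble those used for undirected graphs by Leaf and Seymour \cite{LS15} and in \cite{CC16}.

\begin{lemma}\label{l:grow}
Let $m,r,s$ be positive integers and let $g=m(s+2r)$. Let $\Gamma_1,\ldots,\Gamma_{mg}$ be strongly connected digraphs on a common vertex set of size at least $g+m(r+1)$. Then at least one of the following holds:
\begin{itemize}
\item some path with $r$ edges is contained in at least $s$ of the $\Gamma_i$;
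\item some in-arborescence with $m$ leaves has a schedule.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the first statement fails. We will show by induction on $j\leq m$ that there is an in-arborescence with exactly $j$ leaves and at most $j(r+1)$ vertices, which has a schedule using only indices greater than $(m-j+1)g$. For $j=1$ we take a single vertex.

Suppose that $F$ is such an in-arborescence for some $j<m$, and let $I$ be the set of integers $i$ with $(m-j)g<i\leq(m-j+1)g$. Every index in $I$ is smaller than every index used for $F$. Let us choose distinct vertices $z_i\notin V(F)$, for $i\in I$, and for each $i\in I$ a path $Q_i$ in $\Gamma_i$ which starts at $z_i$ and meets $F$ precisely in its last vertex.

If some $Q_i$ ends at a vertex which is not a leaf, then we add its last edge to $F$ with index $i$, and we are done. So we may assume that every $Q_i$ ends at a leaf. Hence there are a leaf $x_0$ and a set $I_0\subseteq I$ of size at least $g/m=s+2r$ such that $Q_i$ ends at $x_0$ for all $i\in I_0$.

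We now follow these paths backwards. Suppose that for some $0\leq t<r$ we have found a path $x_tx_{t-1}\ldots x_0$, indices $i_1>\cdots>i_t$ in $I$, and a set $I_t\subseteq I_0$ such that:
\begin{itemize}
\item $(x_u,x_{u-1})\in E(\Gamma_{i_u})$ for each $1\leq u\leq t$;
\item $|I_t|\geq s+2(r-t)$, and every element of $I_t$ is smaller than each of $i_1,\ldots,i_t$;
\item for each $i\in I_t$ the path $Q_i$ ends with $x_tx_{t-1}\ldots x_0$ and does not start at $x_t$.
\end{itemize}
Note that this holds for $t=0$.

Suppose first that there are $i,i'\in I_t$ for which the predecessors $y$ and $y'$ of $x_t$ on $Q_i$ and $Q_{i'}$ are different. We add to $F$ the path $x_t\ldots x_0$, with indices $i_t,\ldots,i_1$, and the edges $(y,x_t)$ and $(y',x_t)$, with indices $i$ and $i'$. The vertices $x_1,\ldots,x_t,y,y'$ are distinct and lie outside $F$, and there are $t+2\leq r+1$ of them. The leaf $x_0$ has been replaced by the two leaves $y$ and $y'$, and so we are done.

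Otherwise, let $x_{t+1}$ be the common predecessor of $x_t$ on the paths $Q_i$ with $i\in I_t$, and let $i_{t+1}=\max I_t$. We form $I_{t+1}$ from $I_t$ by removing $i_{t+1}$ and the index $i$ with $z_i=x_{t+1}$, if there is one. The three properties then hold for $t+1$.

This process cannot reach $t=r$, since then $x_r\ldots x_0$ would be contained in $\Gamma_i$ for each of the at least $s$ indices $i\in I_r$. Hence at some point we gain a leaf.
\end{proof}

A repeated path lets us move between lanes without changing their order. An in-arborescence, on the other hand, lets us divert any one of its leaves to its root without disturbing the other leaves. Either is enough for our purposes.

\begin{theorem}\label{t:cycles}
Let $k\geq2$ and let $D$ be a layered digraph. If $D$ contains a linked mixer $U$ of width at least $64k^4$ and length $n=100k^6$ which has $4k^2$ disjoint returns, then $\nu(D)\geq k$.
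\end{theorem}
\begin{proof}
Let $h=4k^2$, $m=2k$, $r=2h$ and $s=4kh$. Then $g=m(s+2r)\leq48k^4$ and $g+m(r+1)\leq64k^4$. Since $kmg+(k+1)h\leq n$, we can choose integers
\[
0<a_1<b_1<a_2<b_2<\cdots<a_k<b_k<n
\]
such that $b_j-a_j=mg$ for each $j$, and such that all other gaps between consecutive terms are at least $h$. Let us call the part of $U$ from $X_{a_j}$ to $X_{b_j}$ the \emph{$j$th stage}.

\begin{claim}\label{c:back}
Let $j\leq j'$, and let $A\subseteq X_{a_j}$ and $B\subseteq X_{b_{j'}}$ with $|A|=|B|=p\leq h$. Then there are $p$ disjoint $B$--$A$ paths in $D$ whose inner vertices avoid the part of $U$ from $X_{a_j}$ to $X_{b_{j'}}$.
\end{claim}
\begin{proof}[Proof of claim]
Take $p$ disjoint returns. By Lemma \ref{l:link} we can link $B$ to their first vertices in $U$, and their last vertices to $A$ in $U$. These two linkages lie on levels at least $\theta_{b_{j'}}$ and at most $\theta_{a_j}$ respectively, and so together with the returns they form the required paths.
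\end{proof}

For each $j$ we apply Lemma \ref{l:grow} to $\Gamma_{a_j+1},\ldots,\Gamma_{b_j}$.

Suppose first that the first outcome holds for some $j$. Then there are lanes $x_1,\ldots,x_{2h}$ such that $x_1x_2\ldots x_{2h}$ is a path in $\Gamma_i$ for at least $s$ indices $i$ with $a_j<i\leq b_j$. Let us call these indices \emph{useful}. By Claim \ref{c:back} there are $h$ disjoint paths, internally disjoint from the $j$th stage, from the vertices of $x_{h+1},\ldots,x_{2h}$ in $X_{b_j}$ to the vertices of $x_1,\ldots,x_h$ in $X_{a_j}$. Let us say that the one starting on $x_v$ ends on $x_{\pi(v)}$. Since $h>(2k-1)^2$, by the Erd\H{o}s--Szekeres theorem \cite{ES35} there are $v_1<\cdots<v_{2k}$ on which $\pi$ is monotone. Let $u_1<\cdots<u_{2k}$ be their images under $\pi$, in increasing order. Note that $u_{2k}\leq h<v_1$.

We claim that the $j$th stage contains disjoint $X_{a_j}$--$X_{b_j}$ paths $W_1,\ldots,W_{2k}$ such that $W_t$ starts on $x_{u_t}$ and ends on $x_{v_t}$. Indeed, in a bag with a useful index we can let one path jump from a lane $x_u$ to the lane $x_{u+1}$, provided that the latter is unoccupied, whilst the other paths follow their lanes. In this way we first move $W_{2k}$, one lane at a time, to $x_{v_{2k}}$, then move $W_{2k-1}$ to $x_{v_{2k-1}}$, and so on. No path is ever obstructed, and we need fewer than $2k\cdot2h=s$ useful indices.

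The paths $W_t$, together with the $2k$ paths leading back from their ends, form a disjoint union of cycles. If $\pi$ is increasing on $v_1,\ldots,v_{2k}$, then $W_t$ is followed by itself. If $\pi$ is decreasing, then $W_t$ is followed by $W_{2k+1-t}$. In either case there are at least $k$ cycles.

So we may assume that for each $j$ there is an in-arborescence $F_j$ with $2k$ leaves which has a schedule in the $j$th stage. For each leaf $x$ of $F_j$ there is a path $J_j(x)$ through the $j$th stage, from the vertex of $x$ in $X_{a_j}$ to the vertex of the root of $F_j$ in $X_{b_j}$, which meets no lane that is a leaf of $F_j$ other than $x$. To find it, we follow the path in $F_j$ from $x$ to the root, make each jump in the bag given by the schedule, and stay on the current lane between jumps.

Next, we construct disjoint paths $O_1,\ldots,O_k,R_1,\ldots,R_k$ in $U$, all ending in $X_{b_k}$, such that:
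\begin{itemize}
\item each $O_t$ starts in $X_{a_1}$;
\item each $R_j$ starts at the vertex of the root of $F_j$ in $X_{b_j}$;
\item in the $j$th stage, each of $O_1,\ldots,O_k,R_1,\ldots,R_{j-1}$ follows a lane which is a leaf of $F_j$.
\end{itemize}
We start the $O_t$ on any $k$ leaves of $F_1$. Suppose that $O_1,\ldots,O_k,R_1,\ldots,R_{j-1}$ have reached $X_{a_j}$, on leaves of $F_j$. We extend them along their lanes to $X_{b_j}$, and start $R_j$ on the root of $F_j$, which is not a leaf. We now have $k+j\leq2k\leq h$ paths. So, if $j<k$, by Lemma \ref{l:link} we can extend them to $X_{a_{j+1}}$ in such a way that they all arrive on leaves of $F_{j+1}$.

By Claim \ref{c:back} there are $k$ disjoint paths from the last vertices of the $R_j$ to the first vertices of the $O_t$, whose inner vertices avoid the part of $U$ from $X_{a_1}$ to $X_{b_k}$. After renumbering the $O_t$, we may assume that these are $B_1,\ldots,B_k$, where $B_j$ leads from $R_j$ to $O_j$. Let $C_j$ be the cycle which follows $O_j$ until it reaches $X_{a_j}$, on the leaf $x$ say, and then follows $J_j(x)$, $R_j$ and $B_j$.

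Outside the paths $J_j(x)$, different cycles use parts of disjoint paths. Within the $j$th stage, each cycle $C_t$ with $t\neq j$ follows $O_t$ or $R_t$, and hence follows a leaf of $F_j$ other than $x$, which $J_j(x)$ avoids. Therefore $C_1,\ldots,C_k$ are disjoint.
\end{proof}

\section{Closing a mixer}\label{s:close}
In order to apply Theorem \ref{t:cycles} we need returns. The trouble is that a walk from the end of a mixer to its start may run through the mixer itself, and could creep backwards through all of it. In a layered digraph, however, every step backwards costs a winding edge. We will show that, if there are walks which only wind a few times, then some part of the mixer can be bypassed.

Let us say that a mixer $U$ in $D$ is \emph{$(K,\ell)$-recurrent} if, for every $Z\subseteq V(D)$ with $|Z|\leq K$, there is a closed walk in $D-Z$ which contains a track of $U$ as a subwalk and traverses winding edges at most $\ell$ times.

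\begin{lemma}\label{l:close}
Let $w,n,h,\ell$ be positive integers, and let
\[
K=w+\ell h,\qquad d=n+\ell h,\qquad N=(\ell+1)d+2(K+1).
\]
If a layered digraph $D$ contains a $(K,\ell)$-recurrent mixer $U$ of length $N$, then it contains a linked mixer of width at least $w$ and length $n$ which has $h$ disjoint returns.
\end{lemma}
\begin{proof}
No set of $K$ vertices meets every track of $U$, and so by Menger's theorem there is a family $\cc{P}$ of $K+1$ disjoint tracks.

We first reroute the closed walks through $\cc{P}$. Given $Z$ with $|Z|\leq K$, take a closed walk in $D-Z$ as in the definition of recurrence, containing a track $Q$. The set $Z$ misses some $P\in\cc{P}$, the interior of one of the first $K+1$ bags, and the interior of one of the last $K+1$ bags. We can cross from $Q$ to $P$ in the former bag, and from $P$ back to $Q$ in the latter, without meeting $Z$ or using a winding edge.

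Let us therefore discard the first and last $K+1$ bags, shorten the members of $\cc{P}$ accordingly, and renumber the remaining sets as $X_0,\ldots,X_{(\ell+1)d}$. We have shown the following.
\begin{equation}\label{e:rec}
\begin{split}
&\text{If $|Z|\leq K$, then $D-Z$ contains some $P\in\cc{P}$, and a walk from the last vertex}\\
&\text{of $P$ to its first vertex which traverses winding edges at most $\ell$ times.}
\end{split}
\end{equation}

For $a\geq1$ and $r\geq0$, an \emph{$(a,r)$-link} is a triple $(P,R,P')$, where $P,P'\in\cc{P}$ and $R$ is a walk from the vertex of $P$ in $X_a$ to the first vertex of $P'$ which traverses winding edges at most $r$ times. A set \emph{meets} the link if it meets $P$, $R$ or $P'$. Let $\rho(a)$ be the least $r\geq0$ such that no set of at most $rh$ vertices meets every $(a,r)$-link.

There are no $(a,0)$-links, and so $\rho(a)\geq1$. Since $\ell h\leq K$, it follows from (\ref{e:rec}) that $\rho(a)\leq\ell$. Hence the sequence $\rho(d),\rho(2d),\ldots,\rho((\ell+1)d)$ is not strictly increasing, and we can choose $a\geq1$ and $b=a+d$ with $\rho(b)\leq\rho(a)$. Let $r=\rho(b)$. Since $r-1<\rho(a)$, there is a set $Z$ of at most $(r-1)h$ vertices which meets every $(a,r-1)$-link.

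Let $\cc{P}'$ be the set of members of $\cc{P}$ which avoid $Z$, so that $|\cc{P}'|\geq K+1-\ell h>w$. Since $d-\ell h=n$, there are indices $a<i_1<\cdots<i_n\leq b$ such that $Z$ misses the interior of each $U_{i_t}$. We form $U'$ by taking the union of:
\begin{itemize}
\item the segments from $X_a$ to $X_b$ of the members of $\cc{P}'$;
\item for each $t$ and all $P,P'\in\cc{P}'$, a path in $U_{i_t}$ from the vertex of $P$ in $X_{i_t-1}$ to the vertex of $P'$ in $X_{i_t}$.
\end{itemize}
With the levels $\theta_a,\theta_{i_1},\ldots,\theta_{i_{n-1}},\theta_b$, this is a linked mixer of width $|\cc{P}'|$ and length $n$. Let $A=X_a\cap V(U')$ and $B=X_b\cap V(U')$. Note that $U'$ avoids $Z$, and that every vertex of $U'$ can be reached from $A$ within $U'$.

Suppose for a contradiction that $U'$ does not have $h$ disjoint returns. By Menger's theorem, applied in $D-\big(V(U')\setminus(A\cup B)\big)$, some set $Z'$ of fewer than $h$ vertices meets every return of $U'$. Since $|Z\cup Z'|\leq rh$, there is a $(b,r)$-link $(P,R,P')$ which is not met by $Z\cup Z'$. In particular $P,P'\in\cc{P}'$, and $R$ starts in $B$.

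We claim that, after its first vertex, $R$ never visits $U'$. Indeed, suppose that it visits $v\in V(U')$. Since $R$ starts on the highest level of $U'$, it has traversed a winding edge by then. Take a path in $U'$ to $v$ from some vertex of $A$, which lies on $P''\in\cc{P}'$ say, and continue from $v$ along $R$. Together with $P''$ and $P'$ this gives an $(a,r-1)$-link which is not met by $Z$, contradicting the choice of $Z$.

So, following $R$ and then $P'$ as far as $X_a$, we obtain a walk from $B$ to $A$ which avoids $Z'$ and has no inner vertex in $U'$. This walk contains a return of $U'$, contradicting the choice of $Z'$.
\end{proof}

\section{Fractional packings and recurrent mixers}\label{s:frac}
It remains to find a recurrent mixer. If $\nu(D)$ is small, then two cycles chosen at random from a fractional packing often meet. This lets us travel forwards by repeatedly switching from one cycle to another, with many choices at each switch. We will select from these routes a sequence of vertices $c_0,c_1,\ldots$, each reachable from the last, and let the paths through these vertices do the mixing. The many alternative routes nearby will ensure that a small set cannot destroy every track.

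The first claim below is in the spirit of the height tables used to find monotone paths in edge-ordered graphs \cite{M17}, and the second is an instance of dependent random choice (see \cite{FS11}).

\begin{lemma}\label{l:find}
Let $k,N\geq2$ and $K,\ell\geq1$ be integers, and let
\[
\eta=\big(10^8KN^5k^{15}\ell^8\big)^{-1}.
\]
Let $D$ be a layered digraph with $\nu(D)<k$. Suppose that there is a probability distribution $\mu$ on the cycles of $D$ with at most $\ell$ winding edges, such that each vertex lies on a $\mu$-random cycle with probability at most $\eta$. Then $D$ contains a $(K,2\ell)$-recurrent mixer of length $N$.
\end{lemma}
\begin{proof}
Let $L=3kN$, $\gamma=(10Lk^2\ell^2)^{-1}$ and $\kappa=K\eta$. By the choice of $\eta$,
\begin{equation}\label{e:const}
\eta\leq\gamma\qquad\text{and}\qquad\frac{6L\kappa}{\gamma^4}<\frac1{k^2}.
\end{equation}

Deleting the winding edges of a cycle leaves forward paths, each with one vertex on every level, which we call its \emph{strands}. We regard strands of different cycles as different objects, and write $C(p)$ for the cycle to which the strand $p$ belongs. Let $\sigma$ be the distribution of a uniformly random strand of a $\mu$-random cycle, and let $\sigma^2$ be the corresponding product measure on ordered pairs. We only consider strands of positive measure. For every set $Z$ of vertices,
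\begin{equation}\label{e:spread}
\sigma\big(\{p\,:\,C(p)\text{ meets }Z\}\big)\leq|Z|\eta.
\end{equation}
Among any $k$ cycles some two meet, and so two independent $\mu$-random cycles meet with probability at least $1/\binom k2$. Since each has at most $\ell$ strands, the pairs of strands which meet have measure at least $(k\ell)^{-2}=10L\gamma$.

We define numbers $t_j(p)$ for each strand $p$ and each $0\leq j\leq 2L$, by reverse induction on $j$. Let $t_{2L}(p)=M-1$. For $j<2L$ and a level $t$, let
\[
\Lambda_j(p,t)=\{q\,:\,q\text{ meets }p\text{ on some level $u$ with }t<u\leq t_{j+1}(q)\}.
\]
We let $t_j(p)$ be the largest level $t$ with $\sigma(\Lambda_j(p,t))\geq\gamma$, and let $t_j(p)=-1$ if there is no such level.

If $t_j(p)\geq0$, we write $v_j(p)$ for the vertex of $p$ on level $t_j(p)$. If also $j<2L$, we write $p\to_jq$ whenever $q\in\Lambda_j(p,t_j(p))$. Note that in this case the set of strands $q$ with $p\to_jq$ has measure at least $\gamma$. Furthermore, each such $q$ satisfies $t_{j+1}(q)>t_j(p)$, and $p\cup q$ contains a forward path from $v_j(p)$ to $v_{j+1}(q)$.

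\begin{claim}\label{c:alive}
The set $S_0=\{p\,:\,t_0(p)\geq0\}$ has measure at least $\gamma$.
\end{claim}
\begin{proof}[Proof of claim]
For each pair of strands which meet, fix a level $u(p,q)=u(q,p)$ on which they do so. Let $E_j$ be the set of such ordered pairs with $u(p,q)\leq\min\{t_j(p),t_j(q)\}$. Then $\sigma^2(E_{2L})\geq10L\gamma$.

Fix $j<2L$ and $p$, and consider the strands $q$ with $(p,q)\in E_{j+1}$ and $u(p,q)>t_j(p)$. Those with $u(p,q)=t_j(p)+1$ all contain the same vertex of $p$, and so have measure at most $\eta$ by (\ref{e:spread}). The others lie in $\Lambda_j(p,t_j(p)+1)$, and so have measure less than $\gamma$ by the maximality of $t_j(p)$. By symmetry it follows that
\[
\sigma^2(E_{j+1}\setminus E_j)\leq2(\eta+\gamma)\leq4\gamma.
\]
Hence $\sigma^2(E_0)\geq10L\gamma-8L\gamma\geq\gamma$. Since $E_0\subseteq S_0\times S_0$, the claim follows.
\end{proof}

For $0\leq a<L$, let us call a pair of strands $(p,p')$ \emph{$a$-thin} if the set of strands $q$ with $p\to_{2a}q\to_{2a+1}p'$ has measure at most $\kappa$.

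\begin{claim}\label{c:drc}
There are strands $q_a$ and sets of strands $R_a\subseteq S_a$ and $S_{a+1}$, for $0\leq a<L$, such that:
\begin{itemize}
\item $p\to_{2a}q_a\to_{2a+1}p'$ for all $p\in R_a$ and $p'\in S_{a+1}$;
\item $\sigma(R_a)\geq\gamma^2/2$ and $\sigma(S_{a+1})\geq\gamma$;
\item the $a$-thin pairs in $R_a\times S_{a+1}$ have measure at most $2\kappa\sigma(R_a)/\gamma^2$.
\end{itemize}
\end{claim}
\begin{proof}[Proof of claim]
Suppose that we have found $S_a$, with $\sigma(S_a)\geq\gamma$ and $t_{2a}(p)\geq0$ for all $p\in S_a$. For $a=0$ this is Claim \ref{c:alive}. Given a strand $q$, let
\[
R(q)=\{p\in S_a\,:\,p\to_{2a}q\}\qquad\text{and}\qquad S(q)=\{p'\,:\,q\to_{2a+1}p'\},
\]
and let $\beta(q)$ be the measure of the set of $a$-thin pairs in $R(q)\times S(q)$.

If $q$ is chosen according to $\sigma$, then the expectation of $\sigma(R(q))$ is at least $\gamma\sigma(S_a)\geq\gamma^2$. Each $a$-thin pair lies in $R(q)\times S(q)$ with probability at most $\kappa$, and so the expectation of $\beta(q)$ is at most $\kappa$. Hence there is a strand $q_a$ with
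\[
\sigma(R(q_a))\geq\frac{\gamma^2}2+\frac{\gamma^2}{2\kappa}\beta(q_a).
\]
Let $R_a=R(q_a)$ and $S_{a+1}=S(q_a)$. Since $R_a$ is non-empty, $t_{2a+1}(q_a)\geq0$. Therefore $\sigma(S_{a+1})\geq\gamma$ and $t_{2a+2}(p')\geq0$ for all $p'\in S_{a+1}$. The remaining properties follow from the choice of $q_a$.
\end{proof}

Let $c_a=v_{2a+1}(q_a)$. By Claim \ref{c:drc}, for $1\leq a<L$ and $p\in R_a$,
\begin{equation}\label{e:hub}
\text{there is a forward path from $c_{a-1}$ to $c_a$ with $v_{2a}(p)$ as an inner vertex.}
\end{equation}

Let us choose strands $p_0,\ldots,p_{L-1}$ independently, where $p_a$ has the distribution $\sigma$ conditioned on $R_a$. Two of the $k$ cycles $C(p_0),C(p_{3N}),\ldots,C(p_{3(k-1)N})$ always meet. So we can fix indices $i$ and $j$, with $i+3N\leq j<L$, such that
\begin{equation}\label{e:meet}
\mathbb{P}\big(C(p_i)\text{ meets }C(p_j)\big)>\frac1{k^2}.
\end{equation}

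We can now define the mixer. For each of the $N+1$ indices $a\in\{i+1,i+3,\ldots,i+2N+1\}$, let $Y_a$ be the set of vertices on the level of $c_a$ which lie on a forward path from $c_{a-1}$ to $c_{a+1}$. Note that $a+1\leq j$, since $N\geq2$, and that $c_a\in Y_a$ by (\ref{e:hub}). Let $U$ be the subdigraph of $D$ induced on the levels from that of $c_{i+1}$ to that of $c_{i+2N+1}$, after deleting, for each such $a$, the vertices on the level of $c_a$ which are not in $Y_a$.

For consecutive indices $a$ and $a+2$ in this list, there is a forward path through $c_{a+1}$ from every vertex of $Y_a$ to every vertex of $Y_{a+2}$, and this path lies in $U$. Hence $U$ is a mixer of length $N$, with $X_t=Y_{i+2t+1}$.

Finally, we show that $U$ is $(K,2\ell)$-recurrent. Let $|Z|\leq K$. By (\ref{e:spread}) and Claim \ref{c:drc}, for each $a$,
\[
\mathbb{P}\big(C(p_a)\text{ meets }Z\big)\leq\frac{\kappa}{\sigma(R_a)}\leq\frac{2\kappa}{\gamma^2}.
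\]
Since $R_{a+1}\subseteq S_{a+1}$, for each $a<L-1$ we also have
\[
\mathbb{P}\big((p_a,p_{a+1})\text{ is $a$-thin}\big)\leq\frac{2\kappa}{\gamma^2\sigma(R_{a+1})}\leq\frac{4\kappa}{\gamma^4}.
\]
The probability that any of these events occurs is at most $6L\kappa/\gamma^4$. So, by (\ref{e:const}) and (\ref{e:meet}), there is a choice of the strands $p_a$ for which none of them occurs and $C(p_i)$ meets $C(p_j)$.

For $i\leq a<j$ the pair $(p_a,p_{a+1})$ is not $a$-thin, and so by (\ref{e:spread}) there is a strand $q$ avoiding $Z$ with $p_a\to_{2a}q\to_{2a+1}p_{a+1}$. Hence $D-Z$ contains a forward path $Q$ through $v_{2i}(p_i),v_{2i+2}(p_{i+1}),\ldots,v_{2j}(p_j)$, which starts at the first of these vertices and ends at the last.

For each $a\in\{i+1,i+3,\ldots,i+2N+1\}$, the path $Q$ passes the level of $c_a$ between $v_{2a}(p_a)$ and $v_{2a+2}(p_{a+1})$. By (\ref{e:hub}) it does so in a vertex of $Y_a$. Therefore $Q$ contains a track of $U$.

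From the end of $Q$ we can follow $C(p_j)$ until we reach $C(p_i)$, and then follow $C(p_i)$ to the start of $Q$. This gives a closed walk in $D-Z$ which contains $Q$ and traverses winding edges at most $2\ell$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $D$ be a digraph with $\nu(D)<k$, and let us write $\tau=\tau(D)$ and $\tau^*=\tau^*(D)$. We may assume that $D$ contains a cycle, so that $k\geq2$. By Lemma \ref{l:layer} we may also assume that $D$ is layered, with $|V_0|=\tau$. Let $\ell=\lceil2\tau/\tau^*\rceil$. By Theorem \ref{t:frac}, $\ell=O(\log^2(4\tau))$.

Let $y$ be a fractional packing of total weight $\tau^*$. The number of winding edges of a cycle $C$ is $|V(C)\cap V_0|$, and
\[
\sum_Cy(C)\,|V(C)\cap V_0|\leq|V_0|=\tau.
\]
Hence the cycles with more than $\ell$ winding edges have total weight at most $\tau/\ell\leq\tau^*/2$. Normalising the weights of the other cycles, we obtain a probability distribution $\mu$ under which each vertex lies on a random cycle with probability at most $2/\tau^*\leq\ell/\tau$.

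Let $w=64k^4$, $n=100k^6$ and $h=4k^2$, and let $K$ and $N$ be as in Lemma \ref{l:close}, with $2\ell$ in place of $\ell$. Then $K=O(k^4\ell)$ and $N=O(k^6\ell^2)$. Let $\eta$ be as in Lemma \ref{l:find}.

If $\ell/\tau\leq\eta$, then by Lemma \ref{l:find} $D$ contains a $(K,2\ell)$-recurrent mixer of length $N$. By Lemma \ref{l:close} it then contains a linked mixer of width at least $w$ and length $n$ with $h$ disjoint returns. So $\nu(D)\geq k$ by Theorem \ref{t:cycles}, a contradiction. Therefore
\[
\tau<\frac{\ell}{\eta}=10^8KN^5k^{15}\ell^9=O\big(k^{49}\ell^{20}\big)=O\big(k^{49}\log^{40}(4\tau)\big),
\]
where the implied constants are absolute. It follows that $\tau=O(k^{49}\log^{40}k)=O(k^{50})$.
\end{proof}

We have made no attempt to optimise the exponent, and it seems likely that the truth is much smaller.

It would also be interesting to know whether mixers can be used to give a polynomial bound in the directed grid theorem of Kawarabayashi and Kreutzer \cite{KK15}, for which an elementary bound is proved in \cite{HKMM24,HKMM26}. Our argument does not apply directly, since a digraph of large directed tree-width need not have a feedback vertex set of comparable size. It is such a set, together with a fractional packing of nearly the same size, which allows us to bound the number of times a walk winds in Lemma \ref{l:close}.

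\end{document}
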